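# Hölder continuity of the Lyapunov exponent with several frequencies is generically false and almost surely true

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goldstein and Schlag introduced the avalanche principle to prove that the Lyapunov exponent and the integrated density of states of an analytic one-frequency Schrödinger operator are Hölder continuous where the exponent is positive. For several frequencies they obtained only a weaker modulus of continuity. We show that their Hölder theorem is false for every Diophantine vector of two or more frequencies. For a Baire-generic analytic potential it fails near every spectral energy with positive exponent. We also show that it is true, with every Hölder exponent below 1/2, for almost every analytic potential.

## 1. Introduction

Fix $\rho>0$ and a Diophantine vector $\omega\in\mathbb T^d$, so that for some $c>0$ and $\tau>d$,
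$$\operatorname{dist}(k\cdot\omega,\mathbb Z)\ge c|k|^{-\tau}\qquad(0\ne k\in\mathbb Z^d).$$
Let $\mathcal A$ be the Banach space of real functions on $\mathbb T^d$ that extend holomorphically to $\{|\operatorname{Im}z_j|<\rho\}$ and continuously to its closure, with the supremum norm $\|\cdot\|_\rho$. For $V\in\mathcal A$ consider
$$(H(x)\psi)(n)=\psi(n+1)+\psi(n-1)+V(x+n\omega)\psi(n)$$
on $\ell^2(\mathbb Z)$. Its transfer matrices and Lyapunov exponent are
$$A_n(x,E)=\prod_{j=n}^{1}\begin{pmatrix}E-V(x+j\omega)&-1\\1&0\end{pmatrix},\qquad L(E)=\inf_n\frac1n\int\log\|A_n(x,E)\|\,dx .$$
Let $\mu_x$ be the spectral measure of $H(x)$ for the vector $\delta_0$. The density of states is $\nu=\int\mu_x\,dx$, and its distribution function is the IDS. The support of $\nu$ is the spectrum $\Sigma$. Put $\Sigma^+=\Sigma\cap\{L>0\}$.

### Known results

For $d=1$, Goldstein and Schlag [GS] proved, under a strong Diophantine condition, that $L$ and the IDS are locally Hölder continuous on $\{L>0\}$. For $d\ge2$ they obtained the modulus
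$$\exp\big(-|\log|E-E'||^{\sigma}\big),\qquad 0<\sigma<1 .$$
Their avalanche principle has since been generalized considerably [DK, O], and Duarte and Klein [DK] extended this modulus to general analytic cocycles. To my knowledge it has remained the best result for $d\geq2$ and $L>0$; see [CSZ, §1.2] for a recent account.

Hölder continuity for $d\ge2$ is known for small potentials [A], where $L$ vanishes on the spectrum. It is known to fail for well-approximable frequencies [ALSZ], and even continuity of $L$ in the cocycle can fail without analyticity [WY].

### New results

From now on $d\ge2$, and $\omega$ is any Diophantine vector.

**Theorem A.** *For every $V$ in a residual subset of $\mathcal A$, there is a dense $G_\delta$ subset of $\Sigma^+$ whose points $E$ satisfy, for every $\alpha>0$,*
$$\limsup_{\varepsilon\to0}\frac{\nu([E-\varepsilon,E+\varepsilon])}{\varepsilon^\alpha}=\infty,\qquad \limsup_{E'\to E}\frac{|L(E')-L(E)|}{|E'-E|^\alpha}=\infty .$$
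*In particular, neither $L$ nor the IDS is Hölder continuous on any open interval that meets $\Sigma^+$.*

For example, if $\lambda>2$, then $L>0$ on all of $\mathbb R$ for every $V$ near $\lambda\cos2\pi x_1$, by Herman's bound and (F2) below. Thus arbitrarily small analytic perturbations of the supercritical almost Mathieu operator, involving a second frequency, destroy Hölder continuity throughout the spectrum.

For the second theorem, let $(e_j)$ be the real trigonometric orthonormal basis of $L^2(\mathbb T^d)$. Choose weights with
$$a_j\ge e^{-C(1+\deg e_j)},\qquad \sum_j a_j\|e_j\|_\rho<\infty .$$
For an arbitrary $V_0\in\mathcal A$ and independent standard Gaussians $\xi_j$, put
$$V=V_0+\sum_j a_j\xi_je_j. \tag{1}$$
This random potential lies in each neighbourhood of $V_0$ with positive probability.

**Theorem B.** *Almost surely the following hold.*

1. *$L$ and the IDS are locally $\alpha$-Hölder on $\{L>0\}$ for every $\alpha<1/2$.*
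2. *For almost every $x$, the spectrum of $H(x)$ in $\{L>0\}$ is pure point, with exponentially decaying eigenfunctions.*

Part 2 is used in the proof of Theorem A. It should be compared with [BG], where $V$ is fixed and a null set of frequencies is removed. Neither theorem decides Hölder continuity for a prescribed potential such as $\lambda(\cos2\pi x_1+\cos2\pi x_2)$.

### Method

When $d\ge2$, analytic interpolation on $\ell$ consecutive points of an orbit costs only $\exp(\ell^{b_0})$ with $b_0<1$. This lets us control resonances separately. For Theorem B we show that multiple resonances are improbable. For Theorem A we create them: a suitably tuned distant resonance adds a multiple of the $k$th power of a linear form to the Taylor polynomial of a local Schur complement. Finitely many such steps produce a band that is flat to any prescribed order.

Wegner estimates obtained by randomizing the sampling function appear, at strong coupling, in work of Chulaevsky and of Chulaevsky and Sodin [CS]. The elimination of double resonances follows the scheme of [BG]. The flattening is analogous to the construction of homoclinic tangencies of high order in [GTS].

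## 2. Preliminaries

Constants $c,C>0$ may change from line to line. On $\mathbb T^d$, $|x|$ is the sup-distance to $0$. The Diophantine condition gives $|n\omega|\ge c|n|^{-\tau}$. It also implies that, for small $\eta$, every orbit segment of length $\eta^{-C}$ is $\eta$-dense.

Besides textbook facts (continuity of the IDS, the Thouless formula, generalized eigenfunction expansions), we use three published results.

**(F1) Large deviations** ([GS]; in the form of [GSV, Theorem 2.1]). There is $\sigma=\sigma(\omega)\in(0,1)$ such that, if $\|V\|_\rho+|E|\le R$, $L(E)\ge3\gamma>0$ and $n\ge n_0(R,\gamma)$, then
$$\operatorname{mes}\{x:\|A_n(x,E)\|<e^{2\gamma n}\}<\exp(-n^\sigma).$$

**(F2) Continuity** ([DK], [P, Theorem 1]). $L$ is continuous in $(V,E)\in\mathcal A\times\mathbb R$.

**(F3) The sublinear bound** ([B, Corollary 9.7]). There is $\delta=\delta(\omega)>0$ such that the following holds for large $\ell$. If $S\subset[0,1]^d$ is semialgebraic, of degree at most $\ell^\delta$ and measure less than $\ell^{-2}$, then any $\ell$ consecutive points of an orbit include at most $\ell^{1-\delta}$ points of $S$.

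For an integer interval $J=[p,q]$, let $H_J$ be the Dirichlet restriction, and put
$$G_J=(H_J(x)-E)^{-1},\qquad D_J=|\det(H_J(x)-E)|.$$
We set $\|G_J\|=\infty$ if $D_J=0$. Cramer's rule gives the following identities and their reflections:
$$|G_J(p,q)|=1/D_J,\qquad |G_J(n,q)|=|G_J(n,n)|/D_{[n+1,q]}. \tag{2}$$
Up to sign, the entries of $A_n$ are the determinants for $[1,n]$, $[2,n]$, $[1,n-1]$ and $[2,n-1]$. Their ratios to the first are minors of $G_{[1,n]}$. Hence
$$1\le\|A_n\|\le D_{[1,n]}\,(1+\|G_{[1,n]}\|)^2. \tag{3}$$
Finally, if $\widetilde H-H_J$ has rank at most $r$ and norm at most $3$, then
$$|\det(\widetilde H-E)|\le D_J\,(1+3\|G_J\|)^r. \tag{4}$$

The first lemma is a version of the "spectral form" of (F1) in [GSV].

**Lemma 1.** *Suppose $\|V\|_\rho+|E|\le R$, $L(E)\ge3\gamma$ and $|J|=n\ge n_1(R,\gamma)$. If $\|G_J\|\le\exp(n^{\sigma/2})$, then $D_J\ge e^{\gamma n}$.*

*Proof.* Take $J=[1,n]$. By (F1) there is $x'$ with $|x'-x|\le\exp(-n^\sigma/d)$ and $\|A_n(x',E)\|\ge e^{2\gamma n}$. Replacing $x$ by $x'$ changes $\|G_J\|$ and $D_J$ by factors of at most $2$. Apply (3) at $x'$. ∎

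**Lemma 2.** *There is $\zeta=\zeta(\omega)\in(0,1)$ with the following property. Fix $V$ and a compact set $I$ on which $L\ge3\gamma>0$. If $\ell$ is large and $\ell^\zeta/2\le n\le\ell^\zeta$, then for every $x$ and every $E\in I$,*
$$\#\{0\le j<\ell:\|A_n(x+j\omega,E)\|<e^{\gamma n}\}\le\ell^{1-2\zeta}.$$

*Proof.* Approximate $V$ on $[0,1]^d$ within $e^{-n^2}$ by an algebraic polynomial of degree $n^3$. Consider the set where the resulting transfer matrix has Hilbert–Schmidt norm at most $2e^{\gamma n}$. It is semialgebraic of degree $O(n^4)$, contains $\{\|A_n\|<e^{\gamma n}\}$, and is contained in the set in (F1). Apply (F3), with $\zeta<\delta/5$. ∎

## 3. Interpolation along an orbit

**Lemma 3.** *Put $\vartheta=1/(20\tau^2)$. For every large $\ell$ there is an integer $B\in[\ell^\vartheta,\ell]$ such that $|n\omega|\ge B^{-1+\vartheta}$ for $1\le n\le B$.*

*Proof.* Suppose not, and put $\omega'=(\omega_1,\omega_2)$. As $B$ runs through the stated range, let $n_1<\dots<n_r$ be the successive minimizers of $|n\omega'|$ on $[1,B]$. Let $p_i\in\mathbb Z^2$ be nearest to $n_i\omega'$, and put $z_i=(n_i,p_i)$ and $\epsilon_i=|n_i\omega'-p_i|$. The $\epsilon_i$ decrease, and
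$$n_1\le2\ell^\vartheta,\qquad \epsilon_r\le\ell^{-1/2},\qquad \epsilon_i\ge cn_i^{-\tau},\qquad \epsilon_i\le2n_{i+1}^{-1+\vartheta}\quad(i<r).$$
Thus $r\ge2$ and $n_{i+1}\le Cn_i^{2\tau}$. Also $n_1\to\infty$ with $\ell$, since $\epsilon_1\le\ell^{-\vartheta/2}$. Therefore
$$|\det(z_i,z_{i+1},z_{i+2})|\le6n_{i+2}\epsilon_i\epsilon_{i+1}\le Cn_{i+1}^{2\tau\vartheta-1/2}<1,$$
and these integer determinants vanish.

Consecutive $z_i$ are not parallel, because $n_i$ increases while $\epsilon_i$ decreases. So every $z_i$ is orthogonal to $(k_0,k)=z_1\times z_2$. Here $k\ne0$ and $|k|\le Cn_2^2\le C\ell^{4\tau\vartheta}$. Orthogonality to $z_r$ gives
$$c|k|^{-\tau}\le|k_0+k\cdot\omega'|\le2|k|\,\ell^{-1/2}.$$
This is impossible for large $\ell$, since $4\tau(\tau+1)\vartheta<1/2$. ∎

**Lemma 4.** *There is $b_0<1$ such that the following holds for each fixed $m$ and all large $\ell$. Let $Z$ be contained in a union of $m$ orbit segments, each of at most $3\ell$ points. Suppose $\operatorname{dist}(z,Z)\ge s$, where $0<s\le1$. Then there is a real trigonometric polynomial $Q_z$ with*
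$$Q_z(z)=1,\qquad Q_z|_Z=0,\qquad \deg Q_z\le\ell^{b_0},\qquad\|Q_z\|_\rho\le s^{-m}\exp(\ell^{b_0}).$$

*Proof.* Take $B$ from Lemma 3. First suppose that $Z$ is nonempty and lies in a segment of $B$ points. Let $z_0\in Z$ be nearest to $z$. Then $Z'=(Z\setminus\{z_0\})\cup\{z\}$ is $\frac12B^{-1+\vartheta}$-separated. With $D=\lceil B^{1-\vartheta/2}\rceil$ and $p=\lceil2/\vartheta\rceil$, put
$$\Phi(x)=\prod_{j=1}^d\Big(\frac{\sin\pi Dx_j}{D\sin\pi x_j}\Big)^{2p}.$$
The matrix $(\Phi(u-v))_{u,v\in Z'}$ has diagonal entries $1$ and off-diagonal entries at most $B^{-2}$. So some combination of translates of $\Phi$, with coefficients of $\ell^1$ norm at most $2$, equals $1$ at $z$ and vanishes on the rest of $Z'$.

Multiply this combination by a real affine function of $(\cos2\pi x_j,\sin2\pi x_j)_j$ that equals $1$ at $z$, vanishes at $z_0$, and has size at most $C/|z-z_0|$. The resulting interpolant has degree at most $CB^{1-\vartheta/2}$ and supremum at most $C/\operatorname{dist}(z,Z)$ on $\mathbb T^d$.

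In general, cut each segment into $O(\ell/B)$ pieces of at most $B$ points, and multiply their interpolants. In each segment, all pieces but one are at distance at least $c\ell^{-\tau}$ from $z$. The product therefore has degree at most $C\ell^{1-\vartheta^2/2}$ and supremum at most $s^{-m}\exp(C\ell^{1-\vartheta}\log\ell)$ on $\mathbb T^d$. Passing to $\|\cdot\|_\rho$ costs a factor $e^{C\deg Q_z}$. Any $b_0\in(1-\vartheta^2/2,1)$ works. ∎

## 4. Proof of Theorem B

In this section $V$ is the random potential (1). Fix $b\in(b_0,1)$.

**Lemma 5.** *Let $Z$ be a fixed set as in Lemma 4, possibly empty. Fix $x$ and $J$ with $\operatorname{dist}(x+J\omega,Z)\ge s$. If $E$ is a measurable function of $V|_Z$, then*
$$\mathbb P\big(\operatorname{dist}(E,\operatorname{spec}H_J(x))\le\varepsilon\ \big|\ V|_Z\big)\le\varepsilon|J|^2s^{-2m}\exp(C\ell^{b_0}).$$

*Proof.* The polynomial $W=\sum_{z\in x+J\omega}Q_z^2$ vanishes on $Z$ and is at least $1$ on $x+J\omega$. Write $W=\sum a_ju_je_j$. The lower bound on $a_j$ gives $\|u\|_2\le|J|s^{-2m}\exp(C\ell^{b_0})$.

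Decomposing $(\xi_j)$ along $u$, we have $V=V^\perp+\xi W/\|u\|_2$, where $\xi$ is a standard Gaussian independent of $V^\perp$. Condition on $V^\perp$, which determines $V|_Z$. Each of the $|J|$ ordered eigenvalues of $H_J(x)$ increases with $\xi$ at rate at least $1/\|u\|_2$. The estimate follows. ∎

**Proposition 6.** *Almost surely, for each compact $I\subset\{L>0\}$ there is $c>0$ such that, for all large powers of two $\ell$, all $x$ and all $E\in I$,*
$$\|G_{[1,\ell]}\|\le\exp(\ell^b)\quad\Longrightarrow\quad D_{[1,\ell]}\ge e^{c\ell}.$$

*Proof.* Call $J$ *resonant* if $\|G_J\|>\exp(|J|^b)$.

*Resonances are sparse.* We claim that almost surely, for all large $n$ and all $(x,E)$, the interval $[1,n^{2/\zeta}]$ contains at most $d+1$ disjoint resonant intervals of length $n$.

It suffices to work on each event $\|V\|_\rho\le R$. Take a net of mesh $\exp(-n^b)$ in $\{(x,E):|E|\le R+3\}$. It has $O(\exp((d+1)n^b))$ points. If the claim fails at $n$, then at some net point there are $d+2$ disjoint intervals $J$ of length $n$ with
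$$\operatorname{dist}(E,\operatorname{spec}H_J)\le C\exp(-n^b).$$
For a given point and given intervals, successive applications of Lemma 5 bound the probability of this by $\exp(-(d+2)n^b+Cn^{b_0})$. There are at most $n^C$ choices of intervals. The Borel–Cantelli lemma proves the claim.

*A dyadic avalanche argument.* Suppose $L\ge3\gamma$ on $I$. Let $n$ be the power of two in $(\ell^\zeta/2,\ell^\zeta]$, and consider the dyadic subintervals of $[1,\ell]$ of length at least $n$. Only $O(\log\ell)$ of them are resonant. Call one of them *clean* if it contains no resonant member of this family, itself included. All but $O(\log^2\ell)$ are clean. Hence $[1,\ell]$ splits into $O(\log^2\ell)$ pieces, each either a maximal clean interval or one of at most $d+1$ resonant intervals of length $n$.

If a clean interval $J$ has halves $J',J''$, then (4) gives
$$\log D_J\ge\log D_{J'}+\log D_{J''}-3|J|^b .$$
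The errors, summed over all generations, are $O(\ell n^{b-1})=o(\ell)$. For a clean interval of length $n$, (3) gives $\log D_J\ge-3n^b$. By Lemma 2, it gives $\log D_J\ge\gamma n-3n^b$ with only $o(\ell/n)$ exceptions. So the product of $D_J$ over the clean pieces is at least $e^{(\gamma-o(1))\ell}$.

On a resonant piece, the first column of the transfer matrix has norm at least $C^{-n}$. Hence adding either $0$ or $1$ to the last diagonal entry of $H_J$ makes $|\det(H_J-E)|\ge C^{-n}/4$.

Let $\widetilde H$ be the direct sum over all pieces, with these modifications. It differs from $H_{[1,\ell]}$ by a matrix of rank $O(\log^2\ell)$ and norm at most $3$. By (4),
$$\log D_{[1,\ell]}\ge(\gamma-o(1))\ell-O(\ell^b\log^2\ell).\qquad∎$$

Let $X_\ell(x,E)$ be the largest of $\|G_J\|$ for the three intervals $J=[-\ell,\ell]$, $[1,\ell]$, $[-\ell,-1]$. Proposition 6 and (2) give, with the same quantifiers,
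$$X_\ell(x,E)\le\exp(\ell^b)\quad\Longrightarrow\quad|G_{[-\ell,\ell]}(0,\pm\ell)|\le e^{-c\ell}. \tag{5}$$

### Hölder continuity

Let $\eta=2^{-p}$, and let $\ell$ be the least power of two with $\exp(\ell^b)\ge1/\eta$. Then $\exp(C\ell^{b_0})=\eta^{-o(1)}$, while $e^{-c\ell}$ is smaller than any power of $\eta$. Put
$$y(x,E)=\min(1,\eta^2X_\ell(x,E)^2),\qquad Y(E)=\int y(x,E)\,dx.$$

Suppose $E\in I$ and $X_\ell\le1/\eta$. The vector $\phi=G_{[-\ell,\ell]}\delta_0$, extended by zero, satisfies $\|(H-E)\phi-\delta_0\|\le2e^{-c\ell}$ by (5). Applying the spectral projection of $[E-\eta,E+\eta]$ gives
$$\mu_x([E-\eta,E+\eta])^{1/2}\le\eta X_\ell+2e^{-c\ell}.$$
If $X_\ell>1/\eta$, then $y=1$. So for small $\eta$,
$$\nu([E-\eta,E+\eta])\le2Y(E)+\eta\qquad(E\in I). \tag{6}$$

Now fix $E\in\mathbb R$. For two phases put $s=\min_{|n|\le2\ell}|x-x'-n\omega|$. Integrating the tail bound of Lemma 5, with $m=1$, gives
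$$\mathbb E\,y(x,E)\le K\eta,\qquad \mathbb E\big(y(x',E)\mid V|_{x+[-\ell,\ell]\omega}\big)\le\min(1,K\eta s^{-2}),$$
where $K=\eta^{-o(1)}$. Since $d\ge2$, the last expression has integral at most $\eta^{1-o(1)}$ in $x'$. Therefore $\mathbb E\,Y(E)^2\le\eta^{2-o(1)}$.

The probability that $Y(E)>\eta^\alpha$ for some $E\in\eta\mathbb Z\cap[-p,p]$ is thus at most $\eta^{1-2\alpha-o(1)}$. This is summable in $p$ when $\alpha<1/2$. By (6), the IDS is almost surely locally $\alpha$-Hölder on the open set $\{L>0\}$. The Thouless formula and the local Hölder estimate for the Hilbert transform give the same for $L$.

### Localization

Call $(x,E)$ *regular* if $L(E)>0$, the equation $H(x)\psi=E\psi$ has an exponentially decaying solution with $\psi(0)\ne0$, and the following holds:

**(R)** For every $\kappa\in(0,1)$ and all large $n$, every interval $J\subset\{j:n^\kappa<|j|\le3n\}$ satisfies $\|G_J\|\le\exp(n^\kappa)$.

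**Proposition 7.** *Almost surely, $(x,E)$ is regular for almost every $x$ and $\mu_x$-almost every $E\in\{L>0\}$.*

Applied to all the phases $x+n\omega$, this proves Theorem B(2).

*Proof.* Fix $x$ and an integer $q$. Consider the event that an eigenvalue of one of the three boxes defining $X_\ell$ is within $2\exp(-\ell^b)$ of $\operatorname{spec}H_J$ for some interval $J\subset\{\ell<|j|\le\ell^q\}$. By Lemma 5, its probability is at most $\exp(-\ell^b+C\ell^{b_0})$. So for almost every $(V,x)$ and every $q$, it occurs for only finitely many $\ell$.

For $\mu_x$-almost every $E$ there is a polynomially bounded solution with $\psi(0)=1$. Suppose also that $L(E)>0$. We use Poisson's formula
$$\psi(n)=-G_{[u,v]}(n,u)\psi(u-1)-G_{[u,v]}(n,v)\psi(v+1). \tag{7}$$
Together with (5), it forces $X_\ell>\exp(\ell^b)$ for all large powers of two $\ell$. By the preceding paragraph, $\|G_J\|\le\exp(\ell^b)$ for all intervals $J\subset\{\ell<|j|\le\ell^q\}$. Taking $\ell\in(n^\kappa/2,n^\kappa]$ and $q>2/\kappa$ gives (R).

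Finally, apply (7) on $[\lceil n/2\rceil,2n]$ and on its reflection. By (2), Lemma 1 and (R) with $\kappa=\sigma/5$, we obtain $|\psi(\pm n)|\le e^{-cn}$ for large $n$. ∎

## 5. Eigenfunctions with balanced velocities

**Lemma 8.** *Let $(x,E)$ be regular.*

1. *For large $n$, both $\|G_{[1,n]}\|$ and $\|G_{[-n,-1]}\|$ are at most $\exp(n^{\sigma/2})$.*
2. *If $(x',E)$ is also regular, then $|x+n\omega-x'|\ge\exp(-|n|^{1/2})$ for large $|n|$.*

*Proof.* (1) Let $u$ be a unit eigenvector of $H_{[1,n]}-E$ with eigenvalue $\lambda$, $|\lambda|\le1$. Pairing with the decaying solution $\psi$ gives
$$\lambda\langle u,\psi\rangle=-u(1)\psi(0)-u(n)\psi(n+1).$$
So $|u(1)|\le C\epsilon$, where $\epsilon=|\lambda|+e^{-cn}$. Put $m=\lfloor n^{\sigma/5}\rfloor$. The recursion gives $|u(j)|\le C^m\epsilon$ for $j\le m$. On $[m+1,n]$ we have
$$(H_{[m+1,n]}-E)u=\lambda u-u(m)\delta_{m+1}.$$
Hence (R) yields $1=\|u\|\le\exp(Cn^{\sigma/5})\epsilon$. This is the required lower bound on $|\lambda|$. The other side is symmetric.

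(2) Otherwise, translate the eigenfunction at $x'$ by $n$ and restrict it to $J=\{j:|j-n|\le|n|/2\}$. This shows that $\|G_J(x)\|\ge c\exp(|n|^{1/2})$, contradicting (R) with $\kappa=1/4$. ∎

For a regular pair with normalized real eigenfunction $\psi$, define the *velocity*
$$v(x,E)=\sum_n\psi(n)^2\,\nabla V(x+n\omega)\in\mathbb R^d .$$

**Proposition 9.** *Let $V$ satisfy the conclusion of Proposition 7. For $\nu$-almost every $E\in\{L>0\}$ there are finitely many regular pairs $(x_i,E)$, with the $x_i$ on distinct orbits, and numbers $c_i>0$ such that $\sum c_i=1$ and $\sum c_iv(x_i,E)=0$.*

*Proof.* For a polynomial $p$, cyclicity of the trace per unit volume gives
$$0=\int\nabla_x\langle\delta_0,p(H(x))\delta_0\rangle\,dx=\iint\nabla V(x)\,p'(E)\,d\mu_x(E)\,dx .$$
So the last integral also vanishes with $p'$ replaced by any bounded Borel function $h$. Take $h$ vanishing outside $\{L>0\}$ and expand in eigenfunctions. Shifting $x$ by $-n\omega$ in the $n$th term gives
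$$\begin{aligned}\iint h\,v\,d\mu_x\,dx&=\sum_n\int\sum_\psi h(E_\psi)\,\psi(0)^2\psi(n)^2\,\nabla V(x+n\omega)\,dx\\&=\int\sum_\psi h(E_\psi)\,\psi(0)^2\sum_n\psi(-n)^2\,\nabla V(x)\,dx=0 .\end{aligned}$$

Disintegrate $d\mu_x(E)\,dx$ over its marginal $\nu$. For $\nu$-almost every $E\in\{L>0\}$, the conditional measure is carried by regular pairs, and $v$ has mean zero. The mean of a bounded $\mathbb R^d$-valued random variable lies in the convex hull of its values, which gives the required relation. Eigenvalues are simple, so pairs on one orbit have the same velocity and can be merged. ∎

## 6. Constructing a flat band

Fix a potential and an energy as in Proposition 9. Subtract the energy from the potential and call the result $V_*$. Throughout this section the energy is $0$. By (F2), there is $\gamma>0$ such that $L(0)\ge3\gamma$ for all potentials near $V_*$. Fix an integer $M\ge2$.

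The *$k$-jet* of a function at a point is its Taylor polynomial of degree $k$. Jets of functions of the variable $y$ are taken at $y=0$.

**Lemma 10.** *Let $Z$ be as in Lemma 4 and $s$-separated, and let $z\in Z$. There is a linear map $T_z$ from real polynomials of degree at most $M$ to $\mathcal A$, of norm at most $s^{-C}\exp(C\ell^{b_0})$, such that $T_z\theta$ has $M$-jet $\theta$ at $z$ and zero $M$-jet at every other point of $Z$.*

*Proof.* Take $Q_z$ for the set $Z\setminus\{z\}$. Put $T_z\theta=Q_z^{M+1}P$, where $P$ is the polynomial of degree at most $M$ in the local coordinates $\sin2\pi(x_j-z_j)$ whose $M$-jet at $z$ is that of $\theta/Q_z^{M+1}$. The norm bound follows from $Q_z(z)=1$ and Cauchy's estimates. ∎

### Systems

We now work with sequences of objects, each term carrying a scale $\ell$, with $\ell\to\infty$. We suppress the index, and all assertions concern sufficiently late terms. A quantity is *tempered* if its size is at most $\exp(\ell^\beta)$ for some fixed $\beta<1$.

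A *system* is a sequence of data $(\ell,V,x_0,\dots,x_m)$, with $m$ fixed and $V\to V_*$ in $\mathcal A$, satisfying two conditions.

* **(S1)** The points $x_i+n\omega$, for $0\le i\le m$ and $|n|\le\ell$, are distinct, and the reciprocal of their minimal distance is tempered. We call the set of these points $Z$.
* **(S2)** For the *half-boxes* $\Lambda=[1,\ell]$ and $[-\ell,-1]$, each $G_\Lambda(x_i)$ is tempered and $D_\Lambda(x_i)\ge e^{c_0\ell}$, for some fixed $c_0>0$.

The $x_i$ are the *centres*. The *profile* at $x_i$ is the Schur complement
$$f_i(y)=V(x_i+y)-G_{[-\ell,-1]}(x_i+y)(-1,-1)-G_{[1,\ell]}(x_i+y)(1,1).$$
At the phase $x_i+y$, let $\phi$ equal $1$ at $0$, $-G_{[1,\ell]}\delta_1$ on $[1,\ell]$, $-G_{[-\ell,-1]}\delta_{-1}$ on $[-\ell,-1]$, and zero elsewhere. Then
$$\begin{gathered}H(x_i+y)\phi=f_i(y)\delta_0+\phi(\ell)\delta_{\ell+1}+\phi(-\ell)\delta_{-\ell-1},\\ \nabla f_i(y)=\sum_n\phi(n)^2\,\nabla V(x_i+y+n\omega).\end{gathered} \tag{8}$$

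We use two observations repeatedly.

**Stability.** For complex $y$ with $|y|\le c/(|J|\,\|G_J(x)\|)$, replacing $x$ by $x+y$ changes $\|G_J\|$ and $D_J$ by factors of at most $2$. Here $c$ depends only on $d$, $\rho$ and a bound for $\|V\|_\rho$. By Cauchy's estimates, the derivatives of a profile, up to any fixed order, are tempered on a ball whose radius has tempered reciprocal.

**Adjustment.** The maps $T_{x_i}$ for the set $Z$ have tempered norm. Adding $T_{x_i}\theta$ to $V$ adds exactly $\theta$ to the $M$-jet of $f_i$. It preserves (S1), (S2) and the $M$-jets of the other profiles. So it yields a system whenever $\|T_{x_i}\theta\|_\rho\to0$.

**Lemma 11.** *There is a system with $f_i(0)=0$ for all $i$ and*
$$\nabla f_0(0)+\sum_{i\ge1}w_i\nabla f_i(0)=0$$
*for some constants $w_i>0$.*

*Proof.* Take $V=V_*$ and the points of Proposition 9, with eigenfunctions $\psi_i$. Lemmas 8 and 1 give (S1) and (S2). At $y=0$, the vector $\phi$ differs from $\psi_i/\psi_i(0)$ by $O(e^{-c\ell})$, by (7). So (8) gives
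$$f_i(0)=O(e^{-c\ell}),\qquad \nabla f_i(0)=v(x_i,0)/\psi_i(0)^2+O(e^{-c\ell}).$$
Remove the errors by adjustment. ∎

### Gluing two centres

This is the main step. It uses up one centre to modify the profile of another.

**Lemma 12.** *Consider a system with $m\ge1$ and $f_1(0)=0$, and let $\lambda$ be the linear part of $f_1$. Let $1\le k\le M$. Let $w$ be real, with $w$ and $1/w$ tempered, and with $w>0$ if $k$ is odd.*

*Then there is a system at a larger scale, with centres indexed by $0,2,\dots,m$, in which*

* *the $k$-jet of profile $0$ is that of $f_0+w\lambda^k$;*
* *for $i\ge2$, the $M$-jet of profile $i$ is that of $f_i$.*

*Proof.* **Step 1: put $x_1$ on the orbit of $x_0$.** Let $\eta=\exp(-\ell^\beta)$, where $\beta<1$ exceeds the exponents in the stability and adjustment bounds and in (S1). Moving the centres by at most $\eta$ preserves (S1) and (S2). The $M$-jets of the profiles can then be restored by an adjustment whose norm tends to zero.

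Choose $N\in[\eta^{-1},\eta^{-C}]$ with $|x_0+N\omega-x_1|\le\eta$, and replace $x_1$ by $x_0+N\omega$. Fix $p$ with $1<p<\min(2,1/b_0)$. The new scale will be $\ell'=\lfloor N^p\rfloor$.

Move $x_2,\dots,x_m$ successively, each by at most $\eta$, so that
$$|x_i-x_j-n\omega|\ge\eta N^{-2}\qquad(i\ne j,\quad i,j\ne1,\quad|n|\le2\ell').$$
This is possible because the excluded volume is $O(\ell'\eta^dN^{-2d})=o(\eta^d)$. Restore the jets. The set
$$Z'=\{x_i+n\omega:\ i\ne1,\ |n|\le\ell'\}$$
contains $Z$ and is $N^{-C}$-separated. Note that $N$ is tempered at scale $\ell$, and that $\ell\le(\log N)^{1/\beta}$.

**Step 2: lengthen the half-boxes without changing the jets.** Deleting the centres cuts the segments of $Z'$ into *gaps*. At phase $x_0$ these are
$$[-\ell',-1],\qquad[1,N-1],\qquad[N+1,\ell'].$$
At phase $x_i$, $i\ge2$, they are $[-\ell',-1]$ and $[1,\ell']$. Each gap $\Gamma$ consists of one or two old half-boxes and an interval whose points belong to $Z'\setminus Z$. Let $S_\Gamma$ be the Schur complement of $H_\Gamma$ onto that interval.

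Apply Lemma 4 to $Z$ and put
$$W=\sum_{z\in Z'\setminus Z}Q_z^{2M+2}.$$
It has tempered norm, has zero $M$-jets on $Z$, and is at least $1$ on $Z'\setminus Z$. Under $V\mapsto V+uW$, every ordered eigenvalue of every $S_\Gamma$ increases with $u$ at rate at least $1$. There are at most $|Z'|$ such eigenvalues. So we can fix $u\in[0,(\ell\|W\|_\rho)^{-1}]$ for which they all have modulus at least $(4\ell\|W\|_\rho|Z'|)^{-1}$.

For a tuple of jets $\theta=(\theta_i)$ with $|\theta|\le e^{-c_0\ell}$, consider
$$V_\theta=V+uW+\sum_iT_{x_i}\theta_i .$$
The last term is exponentially small. Hence $S_\Gamma^{-1}$, and by block inversion $G_\Gamma$, are tempered uniformly in $\theta$.

Define $h_i(y)$ like $f_i(y)$, but with the potential $V_\theta$ and with the two gaps adjacent to $x_i$ in place of its half-boxes. If $\Gamma$ begins with the half-box $\Lambda=[1,\ell]$, the resolvent identity gives
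$$G_\Gamma(1,1)=G_\Lambda(1,1)+G_\Lambda(1,\ell)^2\,G_\Gamma(\ell+1,\ell+1). \tag{9}$$
The other ends are analogous. By (2), (S2) and stability, the $M$-jet of the last term is at most $e^{-2c_0\ell}$ times a tempered quantity. Consequently, as $M$-jets,
$$h_i=f_i+\theta_i-\Psi_i(\theta),$$
where $\Psi$ is continuous and $|\Psi|\le e^{-c_0\ell}$. Brouwer's theorem gives $\theta$ with $\Psi(\theta)=\theta$. Replace $V$ by this $V_\theta$. Now $h_i$ and $f_i$ have the same $M$-jet for every $i$.

Every gap has length at least $N-1$, and $\|G_\Gamma\|\le e^\ell\le\exp((\log N)^{1/\beta})$. Lemma 1 therefore gives
$$e^{\gamma|\Gamma|}\le D_\Gamma\le C^{|\Gamma|}. \tag{10}$$

**Step 3: detune the resonance.** Put $t(y)=G_{[1,N-1]}(x_0+y)(1,N-1)$. At scale $\ell'$, the profile at $x_i$, $i\ge2$, is $h_i$. By the same identity as (9), the profile at $x_0$ is
$$h_0(y)-t(y)^2/h_1(y)$$
wherever $h_1\ne0$. Choose a real $\Delta$ with
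$$\Delta^{k+1}=t(0)^2/w .$$
The sign condition on $w$ permits this. By (2) and (10), $e^{-CN}\le|\Delta|\le e^{-cN}$.

Since $h_1(0)=0$, we have the identity of $k$-jets
$$-\frac{t(y)^2}{h_1(y)-\Delta}=w\,\frac{t(y)^2}{t(0)^2}\sum_{j=0}^k\Delta^{k-j}h_1(y)^j=w\lambda(y)^k+e(y),$$
where $e$ is the $k$-jet of the terms with $j<k$. The number $w$ and the jets of $h_1$ and $t/t(0)$ have size $e^{o(N)}$; for $t/t(0)$ this follows from (2) and stability. Hence $|e|\le e^{-cN+o(N)}$.

Now use Lemma 10 for the set $Z'$ at scale $\ell'$. Its maps have norm at most $N^C\exp(CN^{pb_0})=e^{o(N)}$. Add $T_{x_1}(-\Delta)+T_{x_0}(-e)$ to $V$. This perturbation tends to zero and leaves the $M$-jets of $V$ on all gaps unchanged. On $M$-jets it replaces $h_1$ by $h_1-\Delta$ and $h_0$ by $h_0-e$, and preserves $t$ and the other $h_i$. The new profiles therefore have the required jets.

It remains to check that we have a system at scale $\ell'$. Condition (S1) was arranged in Step 1. Every new half-box is a gap, and so satisfies (S2), except for $[1,\ell']$ at $x_0$. For that one, the Schur complement at the site $N$ is $-\Delta$. Thus
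$$\|G_{[1,\ell']}\|\le e^{CN},\qquad D_{[1,\ell']}=D_{[1,N-1]}\,|\Delta|\,D_{[N+1,\ell']}\ge e^{\gamma\ell'-CN}.$$
Since $N=O(\ell'^{1/p})$ and $p>1$, (S2) holds. ∎

Apply Lemma 12 with $k=1$ repeatedly to the system of Lemma 11. We obtain a system with a single centre whose profile has zero $1$-jet. From it we now produce many centres.

### Splitting a critical centre

**Lemma 13.** *There is a system whose centres are indexed by a disjoint union $\{0\}\cup U_1\cup\dots\cup U_M$, and whose profiles all vanish at $0$, with the following property. Let $\lambda_u$ be the linear part of $f_u$. For $1\le k\le M$, every tempered real homogeneous polynomial of degree $k$ can be written as*
$$\sum_{u\in U_k}w_u\lambda_u^k,$$
*where $w_u$ and $1/w_u$ are tempered, and $w_u>0$ if $k$ is odd.*

*Proof.* Start with the single centre $x$ just constructed and its profile $f$. Choose $\beta_1<\beta_2<1$ larger than the exponents in its stability and adjustment bounds.

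Adjust $f$ by $s\sum_j y_j^2$, with $0\le s\le\exp(-\ell^{\beta_1})$, so that all eigenvalues of its quadratic part have modulus at least $\exp(-\ell^{\beta_1})/(4d)$. Then there is a real matrix $R$ with $\|R^{\pm1}\|\le\exp(\ell^{\beta_1})$ such that the quadratic part of $f(Ry)$ is $q(y)=\sum_j\pm y_j^2$. Pass to a subsequence on which $q$ is fixed. Choose $\epsilon=\pm1$ so that the quadric $\{q=\epsilon\}$ is nonempty.

Put $r=\exp(-\ell^{\beta_2})$ and adjust $f$ by the constant $-\epsilon r^2$. Taylor's formula and stability give
$$F(y):=r^{-2}f(rRy)\longrightarrow q(y)-\epsilon\quad\text{in }C^1\text{ on compact sets}. \tag{11}$$

Since $d\ge2$, the quadric has no isolated points. Even after finitely many of its points are deleted, the positive multiples of the vectors $\nabla q(u)$, for $u$ on the quadric, contain an open set. So the forms $(\nabla q(u)\cdot y)^k$ span the homogeneous polynomials of degree $k$. Choose disjoint finite subsets $U_k=-U_k$ of the quadric, $1\le k\le M$, such that these forms already span for $u\in U_k$. Choose one more point of the quadric for the index $0$.

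By (11), for each chosen $u$ there is a real zero $u'$ of $F$ with $u'\to u$. Take the points $x+rRu'$ as centres. Their mutual distances are at least $cr/\|R^{-1}\|$ and are $o(\ell^{-\tau})$, which gives (S1). Stability gives (S2). The new profiles vanish at $0$, and
$$\lambda_u(Ry)=r\,\nabla F(u')\cdot y .$$

For odd $k$ put $\epsilon_u=1$ on $U_k$. For even $k$ choose signs with $\epsilon_{-u}=-\epsilon_u$. The forms $\epsilon_u(\nabla q(u)\cdot y)^k$, $u\in U_k$, span and come in opposite pairs. So their convex hull contains a ball about $0$. The same is true, with a fixed smaller ball, for
$$\Phi_u=\epsilon_u(\nabla F(u')\cdot y)^k .$$
Every form $P'$ of degree $k$ is therefore a combination of the $\Phi_u$ with coefficients in $[0,C|P'|]$. Applying this to $P'-\sum\Phi_u$, we get
$$P'=\sum c_u\Phi_u,\qquad 1\le c_u\le C(1+|P'|).$$
Given a tempered $P$, take $P'(y)=r^{-k}P(Ry)$ and $w_u=\epsilon_uc_u$. ∎

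**Proposition 14.** *There are potentials $V\to V_*$ and numbers $\varepsilon\to0$ such that*
$$\nu_V([-\varepsilon,\varepsilon])\ge\varepsilon^{\,d/(M+1)+o(1)} .$$

*Proof.* Start with the system of Lemma 13, and treat $k=1,\dots,M$ in turn. Suppose $f_0$ has zero $(k-1)$-jet. Its homogeneous part $P$ of degree $k$ is tempered at the current scale. Gluing preserves the forms $\lambda_u$ of unused centres and only increases the scale. So the bound on $c_u$ in the last proof still gives a representation
$$-P=\sum_{u\in U_k}w_u\lambda_u^k$$
with coefficients admissible in Lemma 12. Apply that lemma once for each $u\in U_k$. Afterwards $f_0$ has zero $k$-jet.

We end with a system with one centre $x$, whose profile has zero $M$-jet. Put $r=e^{-c_0\ell/(M+1)}$. By (8), (2), (S2) and stability, there is a tempered $K\ge1$ such that, for real $|y|\le r$,
$$\phi(0)=1,\qquad\|\phi\|\le K,\qquad\|H(x+y)\phi\|\le Kr^{M+1}.$$
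Let $\varepsilon=2Kr^{M+1}$, and let $\Pi$ be the spectral projection of $H(x+y)$ for $[-\varepsilon,\varepsilon]$. Then $\|(1-\Pi)\phi\|\le1/2$. Hence $|\langle\Pi\delta_0,\phi\rangle|\ge1/2$, and $\|\Pi\delta_0\|\ge1/(2K)$. Integrating over $y$,
$$\nu_V([-\varepsilon,\varepsilon])\ge\frac{r^d}{4K^2}=\varepsilon^{\,d/(M+1)+o(1)}.\qquad∎$$

## 7. Proof of Theorem A

For a bounded open interval $I$ with rational endpoints, let $\mathcal O_I$ be the set of $V$ such that $L>0$ on $\overline I$ and $\Sigma\cap I\ne\emptyset$. It is open, by (F2) and continuity of the spectrum. For $q\in\mathbb N$, let $\mathcal F_{I,q}$ be the set of $V\in\mathcal O_I$ such that
$$\nu_V(J)\le q|J|^{1/q}\quad\text{for every open interval }J\subset I .$$
It is relatively closed in $\mathcal O_I$, since $\nu_V$ depends weakly continuously on $V$.

We claim that $\mathcal F_{I,q}$ has empty interior. Every nonempty open subset of $\mathcal O_I$ contains a potential $V_1$ satisfying the conclusion of Proposition 7. Since $\nu_{V_1}(I)>0$, Proposition 9 applies at some $E\in I$. Apply Proposition 14 to $V_*=V_1-E$ with $M\ge2dq$, and add $E$ back. We obtain potentials converging to $V_1$ that lie outside $\mathcal F_{I,q}$. This proves the claim.

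So the complement of $\bigcup_{I,q}\mathcal F_{I,q}$ is residual. Fix $V$ in it. For $q\ge2$, the set
$$\mathcal G_q=\{E\in\Sigma^+:\ \nu((E-\varepsilon,E+\varepsilon))>\varepsilon^{1/q}\text{ for some }0<\varepsilon<1/q\}$$
is relatively open in $\Sigma^+$. It is also dense. Indeed, if $V\in\mathcal O_I$, then some $J\subset I$ has $\nu(J)>q|J|^{1/q}$. This forces $|J|<1/q$, and every point of the nonempty set $J\cap\Sigma$ lies in $\mathcal G_q$.

Since $\Sigma^+$ is locally compact, $\bigcap_q\mathcal G_q$ is a dense $G_\delta$ in it. Its points satisfy the first assertion of Theorem A.

Let $E$ be such a point. By the Thouless formula, $L$ is the restriction to $\mathbb R$ of $z\mapsto\int\log|z-t|\,d\nu(t)$, which we also denote by $L$. Hence
$$L(E+i\varepsilon)-L(E)\ge\tfrac12(\log2)\,\nu([E-\varepsilon,E+\varepsilon]).$$
In the upper half-plane, $L$ is the Poisson integral of its values on $\mathbb R$. Suppose $|L(E')-L(E)|\le C|E'-E|^\alpha$ for real $E'$ near $E$ and some $\alpha\in(0,1)$. Then the left side is $O(\varepsilon^\alpha)$, contradicting the first assertion. This proves the second assertion. ∎

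## References

[A] S. Hadj Amor, *Hölder continuity of the rotation number for quasi-periodic co-cycles in SL(2,ℝ)*, Comm. Math. Phys. 287 (2009).

[ALSZ] A. Avila, Y. Last, M. Shamis, Q. Zhou, *On the abominable properties of the almost Mathieu operator with well-approximated frequencies*, Duke Math. J. 173 (2024).

[B] J. Bourgain, *Green's Function Estimates for Lattice Schrödinger Operators and Applications*, Ann. of Math. Studies 158, 2005.

[BG] J. Bourgain, M. Goldstein, *On nonperturbative localization with quasi-periodic potential*, Ann. of Math. 152 (2000).

[CS] V. Chulaevsky, S. Sodin, *Anderson localisation in stationary ensembles of quasiperiodic operators*, arXiv:1906.05752.

[CSZ] H. Cao, Y. Shi, Z. Zhang, *Anderson localization and Hölder continuity of the integrated density of states for analytic quasiperiodic Schrödinger operators*, arXiv:2603.07180.

[DK] P. Duarte, S. Klein, *Lyapunov Exponents of Linear Cocycles: Continuity via Large Deviations*, Atlantis Press, 2016.

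[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001), 155–203.

[GSV] M. Goldstein, W. Schlag, M. Voda, *On the spectrum of multi-frequency quasiperiodic Schrödinger operators with large coupling*, Invent. Math. 217 (2019); arXiv:1708.09711.

[GTS] S. Gonchenko, D. Turaev, L. Shilnikov, *Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps*, Nonlinearity 20 (2007).

[O] E. Oregón-Reyes, *The Avalanche Principle and negative curvature*, arXiv preprint, 2019.

[P] M. Powell, *Continuity of the Lyapunov exponent for analytic multi-frequency quasiperiodic cocycles*, arXiv:2210.09285.

[WY] Y. Wang, J. You, *Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles*, Duke Math. J. 162 (2013).
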